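# Bicriteria Approximation Algorithms for the Submodular Prophet Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the Submodular Prophet Problem (SPP), in which a gambler sees independent random elements one at a time and irrevocably selects a set that is independent in a matroid, aiming to maximize a submodular function $f$. For additive $f$, the gambler can secure half the value of a prophet who sees everything in advance. For monotone submodular $f$, the best ratio was, to our knowledge, known only to lie between $0.199$ and $1/2$. We have three main results: (i) the ratio $1/2$ is not attainable, since no policy exceeds $0.433$ even on partition matroids; (ii) on matroids representable over $\mathbb C$ the ratio $1-1/\sqrt e\approx0.393$ is attainable, and it is optimal both against the ex-ante benchmark and when an arrival may offer several elements; and (iii) on every matroid the ratio $(\ln 2)/2\approx 0.346$ is attainable. We also improve the ratios for non-monotone $f$. Each policy is obtained by converting an offline bicriteria algorithm.

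## 1 Introduction

A function $f:2^U\to\mathbb R$ is *submodular* if the gain $f(A\cup\{u\})-f(A)$ from an element $u\notin A$ can only shrink as $A$ grows. It is *monotone* if these gains are nonnegative. Such functions describe the coverage of a summary, the reach of an advertising campaign and the combined skills of a team. In these applications the candidates often appear one at a time, and only their distribution is known beforehand. Rubinstein and Singla [20] modeled this situation as follows.

**Problem 1 (Submodular Prophet (SPP)).** We are given disjoint finite sets $U_1,\dots,U_n$ with union $U$, a matroid $M$ on the days $[n]$, and a submodular $f:2^U\to\mathbb R_{\ge0}$. Independently of the other days, day $i$ offers at most one element of $U_i$, and it offers $u$ with known probability $q_u$. The gambler accepts or rejects each offer at once, and the days with accepted offers must be independent in $M$. The goal is to maximize the expected $f$ value of the accepted set.

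An adversary orders the days. It may choose the next day from the history so far, but it does not see future offers. A policy has ratio $\alpha$ if it earns at least $\alpha$ times the expected offline optimum. Kleinberg and Weinberg [14] proved that the best ratio for additive $f$ is $1/2$. Whether this extends to monotone submodular $f$ has remained open. Our contributions are:

- **(i)** We answer this question in the negative. For weighted coverage functions and partition matroids, no policy beats $1-\omega<0.433$, where $\omega=e^{-\omega}$.
- **(ii)** For monotone $f$ and linear matroids, we give a policy with ratio $1-1/\sqrt e$. This constant is optimal against the ex-ante benchmark. It is also optimal against the prophet when each day offers a menu of elements. For a rationally represented matroid, we come within $\epsilon$ of it in polynomial time.
- **(iii)** For monotone $f$ and every matroid, we obtain $(\ln2)/2$. The previous bound was about $0.199$.
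- **(iv)** For non-monotone $f$, we obtain $1/(2\sqrt e)\approx0.303$ on linear matroids and $2/\sqrt e-1\approx0.213$ on every matroid. The previous bound was about $0.05$.

Some gaps remain. Against the prophet in Problem 1, the best monotone ratio lies in $[0.393,0.433]$ for linear matroids and in $[0.346,0.433]$ for all matroids. We do not claim that the non-monotone ratios are optimal, and we claim polynomial running time only in (ii). Table 1 in the appendix collects the bounds.

### 1.1 Preliminary definitions

We use the following conventions.

(i) A set $S\subseteq U$ is *feasible* if it has at most one element from each day and its days are independent in $M$. The feasible sets form a matroid on $U$, with rank function $\mathrm{rk}$ and independence polytope $P$. We discard elements that have $q_u=0$ or lie in no feasible set.

(ii) We write $S+u$ for $S\cup\{u\}$, and $\Delta f(S,u)=f(S+u)-f(S)$. The multilinear extension is $F(y)=\mathbb E f(R)$, where $R$ contains each $u$ independently with probability $y_u$.

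(iii) $OPT$ is the prophet's expected value. The *ex-ante benchmark* $OPT_{ex}$ is the maximum of $\mathbb Ef(O)$ over random feasible sets $O$ with $\Pr[u\in O]\le q_u$ for all $u$. The prophet's choice is such a set, so $OPT\le OPT_{ex}$.

(iv) Throughout, $O$ denotes a maximizer in (iii), and $x_u=\Pr[u\in O]$. Thus $x\in P$ and $x\le q$. By passing to subsets, we may assume that no realization of $O$ has a subset of larger value.

(v) A distribution $\mu$ on feasible sets is *$(\alpha,\beta)$-bicriteria* if $\mathbb E_{S\sim\mu}f(S)\ge\alpha\,OPT_{ex}$ and
$$\mu(S+u)\le\beta\,q_u\,\mu(S)\qquad\text{for all }S\subseteq U,\ u\notin S.$$

(vi) A matroid is *linear* if it is representable over $\mathbb C$. Uniform, partition, laminar, graphic, cographic and transversal matroids are all linear.

(vii) In *SPP with menus*, day $i$ offers a random subset of $U_i$, independently of the other days. The gambler and the prophet each take at most one element from it.

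### 1.2 Related Work

For additive $f$, the ratio $1/2$ holds against the prophet [14] and against the ex-ante benchmark [16]. Rubinstein and Singla [20] gave the first constant ratio for SPP, using online contention resolution schemes [12]. Chekuri and Livanos [6] improved it to about $1/7.4$ for monotone $f$. Qiu and Singla [19] reached about $1/5.02$ for monotone $f$ and $1/20.1$ in general. These algorithms are efficient and tolerate an adversary who knows future offers, which ours do not. We know of no better bounds for general matroids in our model. Abdi et al. [1] recently found optimal ratios for the monotone submodular *secretary* problem, where the order is random.

Our method resembles the work of Chen and Crawford [7] on submodular cover. They treat the length of a greedy run as a parameter that trades value against violation of a constraint. They analyze this trade-off with a distorted objective, in the manner of [10, 13], and then convert the bicriteria algorithm into an algorithm for their target problem. Our trade-off involves a different constraint, namely how often an element may be used relative to how often it is offered. They lengthen the run in order to approach full value. We shorten it until the constraint holds exactly.

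Several ingredients have known sources. Order-independent output distributions, and their construction by maximum entropy for Rayleigh-type matroids, appear in the stationary contention resolution schemes of Aminian, Niazadeh and Nuti [2]. Lemma 3 is a case of submodular dominance [8, 19]. Lemma 4 is the Poisson-clock argument of [4, 11]. Lemma 6 uses the exchange inequality behind [14]. Our hard instances use the partition systems of Feige [9].

## 2 Algorithms and Theoretical Guarantees

Section 2.1 converts bicriteria distributions into online policies. Section 2.2 constructs such distributions for monotone $f$, first for linear matroids and then for all matroids. Section 2.3 removes monotonicity, and Section 2.4 gives the upper bounds. All proofs are in the appendix.

### 2.1 Converting bicriteria distributions

The policy `convert-online` takes a distribution $\mu$ and reveals a sample from it one day at a time.

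**Algorithm 1** `convert-online`

**Input:** a distribution $\mu$ on feasible sets. **Output:** $A\subseteq U$.

1. $A\gets\emptyset$, $W\gets\emptyset$.
2. For each arriving day $i$:
   - If $u$ is offered, let $p_u=\Pr_{S\sim\mu}[u\in S\mid S\cap W=A]$, and add $u$ to $A$ with probability $p_u/q_u$.
   - $W\gets W\cup U_i$.
3. Return $A$.

**Theorem 1.** *If $\mu$ is $(\alpha,\beta)$-bicriteria with $\beta\le1$, then `convert-online` is well defined and its output has distribution $\mu$. It therefore earns at least $\alpha\,OPT_{ex}$.*

The next lemma carries every guarantee against $OPT_{ex}$ over to menus. It also carries upper bounds in the opposite direction.

**Lemma 1.** *For every instance $I$ with menus there is an instance $I'$ of Problem 1, with the same days, matroid and objective, such that $OPT_{ex}(I')\ge OPT(I)$. Every policy for $I'$ can be simulated in $I$ with the same expected value.*

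### 2.2 Monotone submodular prophet

We begin with linear matroids. For a Hermitian matrix $H$ indexed by $U$ with $0\preceq H\preceq I$, the determinantal distribution $\mathrm{DPP}(H)$ is defined by $\Pr[A\subseteq S]=\det H_A$. Call $K$ a *kernel for $z$* if $0\preceq K\preceq I$, the diagonal of $K$ is $z$, and $\det K_S=0$ for every infeasible $S$.

The algorithm `det-bi` runs a fractional process for time $t$ and rounds the result with a determinantal distribution.

**Algorithm 2** `det-bi`

**Input:** $t\in(0,1)$. **Output:** a feasible set.

1. $y_u(t)\gets1-e^{-tx_u}$ for all $u\in U$.
2. $K\gets$ a kernel for $y(t)/t$.
3. Return a sample from $\mathrm{DPP}(tK)$.

**Theorem 2.** *For monotone $f$ and linear $M$, the output of `det-bi` is $\left(1-e^{-t},\frac{t}{1-t}\right)$-bicriteria. Taking $t=1/2$ gives a policy that earns at least $(1-1/\sqrt e)\,OPT_{ex}$.*

Three lemmas are needed. The first provides the kernel, the second shows that rounding loses no value, and the third bounds the growth of the distorted objective.

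**Lemma 2.** *If $M$ is linear, then every $z\in P$ has a kernel.*

**Lemma 3.** *If $S\sim\mathrm{DPP}(H)$, then $\mathbb Ef(S)\ge F(\operatorname{diag}H)$ for every submodular $f$.*

**Lemma 4.** *Let $R_s$ be independent of $O$ and contain each $u$ independently with probability $y_u(s)=1-e^{-sx_u}$. For every submodular $f$,*
$$\frac{d}{ds}\left[e^sF(y(s))\right]\ge e^s\,\mathbb Ef(R_s\cup O).$$

As stated, `det-bi` needs the optimal vector $x$. Continuous greedy can be used in its place.

**Theorem 3.** *Suppose that $f$ is monotone and given by a value oracle, that $q$ is rational, and that $M$ is given by rational vectors. For every $\epsilon>0$ there is a policy that earns at least $(1-1/\sqrt e-\epsilon)\,OPT_{ex}$ in time polynomial in the input length and $1/\epsilon$.*

For a general matroid no kernel is available, so we grow the set directly. List each realization of $O$ in greedy order $o_1,\dots,o_r$. That is, with $O_j=\{o_1,\dots,o_j\}$, the element $o_j$ maximizes $\Delta f(O_{j-1},\cdot)$ over $O\setminus O_{j-1}$. Call this maximum $w_j$. Submodularity and convention (iv) give $w_1\ge\dots\ge w_r\ge0$. For a feasible set $T$, the *survivors* of $O$ are
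$$O^T=\{o_j:\ o_j\notin\operatorname{span}(T\cup O_{j-1})\}.$$
The algorithm `stoch-matroid-bi` repeatedly adds a random survivor.

**Algorithm 3** `stoch-matroid-bi`

**Input:** $t>0$. **Output:** a feasible set.

1. $T\gets\emptyset$.
2. At each ring during $[0,t]$ of a Poisson clock of rate $|U|$:
   - Draw a fresh copy of $O$ and a uniformly random $u\in U$.
   - If $u\in O^T$, set $T\gets T+u$.
3. Return $T$.

**Theorem 4.** *For monotone $f$ and any matroid, the output of `stoch-matroid-bi` is $(te^{-t},\,e^t-1)$-bicriteria. Taking $t=\ln2$ gives a policy that earns at least $\frac{\ln 2}{2}\,OPT_{ex}$.*

Let $T_s$ be the set at time $s$, and let $\mu_s$ be its distribution. The main step is Lemma 5. Its proof rests on two properties of survivors: enlarging $T$ never creates one, and adding one element to $T$ destroys at most one.

**Lemma 5.** *For all $s\ge 0$, $S\subseteq U$ and $u\notin S$, we have $\mu_s(S+u)\le(e^s-1)\,x_u\,\mu_s(S)$.*

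The value is controlled by the next two lemmas, in which $O$ is independent of $T_s$. We write $w(A)=\sum_{j:\,o_j\in A}w_j$ for $A\subseteq O$.

**Lemma 6.** *For each realization of $O$, we have $\mathbb E\,w(O^{T_s})\ge e^{-s}w(O)$.*

**Lemma 7.** *For every nonnegative submodular $f$,*
$$\frac{d}{ds}\left[e^s\,\mathbb Ef(T_s)\right]\ge e^s\,\mathbb Ef(T_s\cup O)-(e^s-1)\,OPT_{ex}.$$

### 2.3 Non-monotone submodular prophet

Theorems 2 and 4 use monotonicity only to say that adding the current set to $O$ does not lower its value. Chen and Crawford [7] replace that step by the observation that one of many disjoint sets does little harm to $O$. A fractional form of this observation (Fact 2 in the appendix) applies to our algorithms, because a short run contains each element with small probability.

**Theorem 5.** *Let $f$ be nonnegative and submodular.*

*(a) For linear $M$, the output of `det-bi` is $\left(te^{-t},\frac t{1-t}\right)$-bicriteria.*

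*(b) For any $M$, the output of `stoch-matroid-bi` is $\left((2t+1)e^{-t}-1,\ e^t-1\right)$-bicriteria.*

*Taking $t=1/2$ gives the ratios $1/(2\sqrt e)$ and $2/\sqrt e-1$, respectively.*

### 2.4 Upper bounds

Our hard instances impose two losses at once. The gambler must reserve capacity for rare late offers. The gambler also cannot tell which early offers will fit together, so the accepted ones overlap as random sets would.

**Theorem 6.** *For every $\epsilon>0$, the following hold on suitable instances with a weighted coverage function, a partition matroid and a fixed, known order. They apply to policies with unlimited computation.*

*(a) With menus, no policy earns more than $(1-1/\sqrt e+\epsilon)\,OPT$.*

*(b) In Problem 1, no policy earns more than $(1-1/\sqrt e+\epsilon)\,OPT_{ex}$.*

*(c) In Problem 1, no policy earns more than $(1-\omega+\epsilon)\,OPT$, where $\omega\approx0.5671$ solves $\omega=e^{-\omega}$.*

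Together with Theorem 2 and Lemma 1, parts (a) and (b) show that $1-1/\sqrt e$ is the exact constant for linear matroids in both of those settings. Part (c) separates SPP from the additive problem.

## A Appendix for Section 2

The proofs follow the order of Section 2.

**Table 1:** Bounds on the best ratio. Every lower bound also holds against $OPT_{ex}$ and with menus.

| Objective | Matroid | Lower bound | Upper bound, menus or ex-ante | Upper bound, Problem 1 |
|---|---|---|---|---|
| monotone | linear | $1-1/\sqrt e$ | $1-1/\sqrt e$ | $1-\omega$ |
| monotone | any | $(\ln2)/2$ | $1-1/\sqrt e$ | $1-\omega$ |
| general | linear | $1/(2\sqrt e)$ | $1-1/\sqrt e$ | $1-\omega$ |
| general | any | $2/\sqrt e-1$ | $1-1/\sqrt e$ | $1-\omega$ |

We use two published facts.

**Fact 1** ([15, 17]). *For Hermitian $H$ with $0\preceq H\preceq I$, the distribution $\mathrm{DPP}(H)$ exists and is unique. If $S\sim\mathrm{DPP}(H)$, then:*

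*(a) When $H\prec I$ and $L=H(I-H)^{-1}$, we have $\Pr[S=A]=\det L_A/\det(I+L)$.*

*(b) For $A\subseteq W$, we have $\Pr[S\cap W=A]=|\det(H_W-I_{W\setminus A})|$, where $I_{W\setminus A}$ is the diagonal indicator matrix of $W\setminus A$.*

*(c) Two nondecreasing functions of $S$ that depend on disjoint sets of elements have nonpositive covariance.*

**Fact 2** ([3]). *If $g$ is nonnegative and submodular, and a random set $R$ contains each element with probability at most $p$, then $\mathbb Eg(R)\ge(1-p)g(\emptyset)$.*

### A.1 Additional content for Section 2.1

**Proof of Theorem 1.** Suppose that the event $\{S\cap W=A\}$ has positive probability under $\mu$, as it does initially. Let $u$ belong to the current day. Summing over the sets $S'$ with $S'\cap W=A$ and $u\notin S'$,
$$\Pr[S\cap W=A,\ u\in S]=\sum_{S'}\mu(S'+u)\le q_u\sum_{S'}\mu(S')\le q_u\Pr[S\cap W=A].$$
Hence $p_u\le q_u$, and the acceptance probability is at most 1.

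The current offer is independent of the history, so the policy accepts $u$ with conditional probability exactly $p_u$. A feasible set has at most one element per day. Therefore the day's outcome has the same conditional distribution as $S\cap U_i$ given $S\cap W=A$. In particular, the new conditioning event again has positive probability.

It follows that for each fixed set $B$, the quantity $\Pr_\mu[S=B\mid S\cap W=A]$ is a martingale over the days, however the adversary picks them. It starts at $\mu(B)$ and ends as the indicator that the output is $B$. ∎

**Proof of Lemma 1.** Fix a tie-breaking rule for the prophet in $I$, and let $q_u$ be the probability that the prophet takes $u$. These numbers sum to at most 1 on each day, so they define an instance $I'$. The prophet's set shows that $OPT_{ex}(I')\ge OPT(I)$.

To simulate a policy for $I'$, proceed as follows on day $i$. Combine the real menu with fresh samples of all other menus, compute the prophet's choice, and offer its day-$i$ element, if any, to the policy. This element lies in the real menu. It equals $u$ with probability $q_u$, independently of the other days. ∎

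### A.2 Additional content for Section 2.2

**Proof of Lemma 2.** Give each element the vector that represents its day, and let $G$ be the Gram matrix of these vectors. Then $\det G_S>0$ if $S$ is feasible, and $\det G_S=0$ otherwise. For $\theta\in\mathbb R^U$, set
$$D=\operatorname{diag}(e^{\theta_u/2}),\qquad L_\theta=DGD,\qquad K_\theta=L_\theta(I+L_\theta)^{-1}.$$
By Fact 1(a), $\mathrm{DPP}(K_\theta)$ gives $S$ probability proportional to $e^{\theta(S)}\det G_S$, where $\theta(S)=\sum_{u\in S}\theta_u$. It is supported on feasible sets, so $\det(K_\theta)_S=0$ for infeasible $S$.

Suppose first that $z$ is in the interior of $P$, and consider the convex function
$$\psi(\theta)=\ln\sum_Se^{\theta(S)}\det G_S-\langle z,\theta\rangle.$$
For some $\kappa>0$ and all $\theta$, we have $\max_{S\text{ feasible}}\theta(S)-\langle z,\theta\rangle\ge\kappa\|\theta\|$. So $\psi$ tends to infinity with $\|\theta\|$ and has a minimizer $\theta^*$. Since $\nabla\psi(\theta)=\operatorname{diag}K_\theta-z$, the matrix $K_{\theta^*}$ is a kernel for $z$.

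The polytope $P$ contains $0$ and all unit vectors, so its interior is dense in it. The set of matrices with $0\preceq K\preceq I$ and $\det K_S=0$ for all infeasible $S$ is compact. A convergent subsequence therefore gives a kernel for each boundary point. ∎

**Proof of Lemma 3.** Number the elements $u_1,\dots,u_N$. Let $R$ be independent of $S$ and contain each $u$ independently with probability $H_{uu}$. Let $Z_j$ agree with $S$ on $u_1,\dots,u_j$ and with $R$ on the other elements. Put $h=\Delta f(Z_j\setminus\{u_j\},u_j)$. Then
$$\mathbb Ef(Z_j)-\mathbb Ef(Z_{j-1})=\mathbb E[\mathbf 1_{u_j\in S}\,h]-H_{u_ju_j}\mathbb E h,$$
because $h$ is independent of the event $u_j\in R$. Given $R$, submodularity makes $h$ a nonincreasing function of $S\cap\{u_1,\dots,u_{j-1}\}$. By Fact 1(c), the right side is nonnegative. Summing over $j$ gives $\mathbb Ef(S)\ge\mathbb Ef(R)$. ∎

**Proof of Lemma 4.** We have $y_u'(s)=x_u(1-y_u(s))$ and $(1-y_u(s))\,\partial_uF(y(s))=\mathbb E\Delta f(R_s,u)$. By submodularity,
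$$\frac d{ds}F(y(s))=\sum_ux_u\,\mathbb E\Delta f(R_s,u)=\mathbb E\sum_{u\in O}\Delta f(R_s,u)\ge\mathbb Ef(R_s\cup O)-F(y(s)).$$
Rearranging and multiplying by $e^s$ gives the claim. ∎

**Proof of Theorem 2.** Since $y(t)/t\le x$ and $P$ is down-closed, Lemma 2 provides $K$, and $K_{uu}\le q_u$. The distribution $\mu=\mathrm{DPP}(tK)$ is supported on feasible sets.

Let $L=tK(I-tK)^{-1}$. The eigenvalues of $K$ lie in $[0,1]$, so $L\preceq\frac t{1-t}K$. Fischer's inequality for positive semidefinite matrices gives $\det L_{S+u}\le L_{uu}\det L_S$. By Fact 1(a),
$$\mu(S+u)\le L_{uu}\,\mu(S)\le\frac t{1-t}\,q_u\,\mu(S).\tag{1}$$

By monotonicity, $\mathbb Ef(R_s\cup O)\ge OPT_{ex}$. Integrating Lemma 4 gives $F(y(t))\ge(1-e^{-t})OPT_{ex}$. The diagonal of $tK$ is $y(t)$, so Lemma 3 gives the same bound for $\mathbb E_\mu f$. At $t=1/2$, Theorem 1 applies. ∎

**Proof of Theorem 3.** We prove the bound with error $O(\epsilon)$ for rational $\epsilon<1/4$, which suffices. Subtracting a constant, assume $f(\emptyset)=0$. Let $N=|U|$ and $Q=\{z\in P:z\le q\}$. Linear functions can be maximized over $Q$ in polynomial time [18]. Also $q_uf(\{u\})\le OPT_{ex}$ for every $u$, as witnessed by the set that equals $\{u\}$ with probability $q_u$ and is empty otherwise.

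*Finding the marginals.* We run continuous greedy [5] for time $1/2$. Start at $y=0$ and take $m=\lceil N^2/\epsilon\rceil$ steps. In each step, estimate every $\partial_uF(y)$ within $\epsilon f(\{u\})/N$ by sampling. Then choose $v\in Q$ maximizing the estimated gradient, and add $v/(2m)$ to $y$. The sampled marginal gains lie in $[0,f(\{u\})]$. By Hoeffding's inequality, polynomially many samples make all estimates accurate with probability at least $1-\epsilon$.

On that event, the estimation error at any point of $Q$ is at most $\epsilon\,OPT_{ex}$. Monotonicity and submodularity give $\langle x,\nabla F(y)\rangle\ge OPT_{ex}-F(y)$. Since $|\partial_u\partial_{u'}F|\le f(\{u\})$, the second-order error of a step is at most $N^2OPT_{ex}/(8m^2)$. Each step thus increases $F$ by at least $((1-3\epsilon)OPT_{ex}-F(y))/(2m)$. At the end,
$$2y\in Q,\qquad F(y)\ge(1-e^{-1/2})(1-3\epsilon)\,OPT_{ex}.$$

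*Finding the kernel.* Put $z=(1-2\epsilon)2y+\epsilon q/N$. Then $z\in(1-\epsilon)Q$ and $z_u\ge\epsilon q_u/N$, so $z$ is interior to $P$. Take $\psi$ and $\theta^*$ from the proof of Lemma 2. Let $c=\min_{S\text{ feasible}}\det G_S$ and $C=\det(I+G)$, whose logarithms are polynomially bounded. Since $z\in(1-\epsilon)P$,
$$\ln c+\epsilon\max_{S\text{ feasible}}\theta^*(S)\le\psi(\theta^*)\le\psi(0)=\ln C.$$
Hence $\theta_u^*\le\ln(C/c)/\epsilon$. Also $z_u=(K_{\theta^*})_{uu}\le e^{\theta_u^*}G_{uu}$, which bounds $\theta_u^*$ from below. So $\theta^*$ lies in a box of polynomial size.

On this box, $\psi(\theta)=\ln\det(I+L_\theta)-\langle z,\theta\rangle$ can be evaluated to polynomially many bits in polynomial time. The ellipsoid method [18] therefore minimizes it to exponentially small error. Its Hessian is a covariance matrix of norm at most $N$, so $\|\nabla\psi(\theta)\|^2\le2N(\psi(\theta)-\psi(\theta^*))$. After rounding the entries of $D$ to rationals, we obtain a rational matrix $K=K_\theta$ whose diagonal lies between $(1-\epsilon)z$ and $(1+\epsilon)z$.

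*Running the policy.* We have $K_{uu}\le q_u$, so (1) holds for $\mathrm{DPP}(K/2)$ with $t=1/2$. We also have $K_{uu}/2\ge(1-3\epsilon)y_u$. The function $F$ is monotone, and concave along nonnegative directions. So Lemma 3 bounds the value from below by $(1-3\epsilon)F(y)$. By Fact 1(b), each probability $p_u$ in `convert-online` is a ratio of determinants. ∎

We turn to `stoch-matroid-bi`. For feasible $T$ and any set $A$, write $\mathrm{rk}_T(A)=\mathrm{rk}(T\cup A)-\mathrm{rk}(T)$. The definition of survivors gives three properties:

- **(S1)** $|O^T\cap O_j|=\mathrm{rk}_T(O_j)$ for every $j$.
- **(S2)** $O^T$ is disjoint from $T$, and $T\cup O^T$ is feasible.
- **(S3)** $O^{T'}\subseteq O^T$ whenever $T\subseteq T'$.

The process $T_s$ is a Markov chain on feasible sets that adds $u$ at rate $\rho_u(T)=\Pr[u\in O^T]$. By (S3), $\rho_u$ is nonincreasing in $T$, and $\rho_u(T)\le\rho_u(\emptyset)=x_u$. By (S1), the total rate is $\lambda(T)=\mathbb E\,\mathrm{rk}_T(O)$. Consequently, for feasible $T+u$,
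$$\lambda(T)-\lambda(T+u)\le1.\tag{2}$$

**Proof of Lemma 5.** We may assume that $S+u$ is feasible, and we use induction on $|S|$. Let $b(s)=e^s-1$ and
$$d(s)=b(s)\,x_u\,\mu_s(S)-\mu_s(S+u),$$
so that $d(0)=0$. The forward equation of the chain is
$$\mu_s'(S)=\sum_{v\in S}\mu_s(S-v)\,\rho_v(S-v)-\lambda(S)\,\mu_s(S).$$
Applying it to $S$ and to $S+u$ gives
$$\begin{aligned}d'+\lambda(S+u)\,d={}&\Big[b'x_u-\rho_u(S)-b\,x_u\big(\lambda(S)-\lambda(S+u)\big)\Big]\mu_s(S)\\&+\sum_{v\in S}\Big[b\,x_u\,\mu_s(S-v)\,\rho_v(S-v)-\mu_s(S-v+u)\,\rho_v(S-v+u)\Big].\end{aligned}$$
By (2), the first bracket is at least $x_u(b'-1-b)=0$. Each bracket in the sum is nonnegative, by the induction hypothesis for $S-v$ and the monotonicity of $\rho_v$. The sum is empty in the base case $S=\emptyset$. Thus $e^{\lambda(S+u)s}d(s)$ is nondecreasing, and $d(s)\ge0$. ∎

**Proof of Lemma 6.** Fix a set $A$ and a feasible set $T$. Let $B$ be the survivors of an independent copy of $O$. For $u\in B$, the difference $\mathrm{rk}_T(A)-\mathrm{rk}_{T+u}(A)$ is 1 if $u\in\operatorname{span}(T\cup A)$, and 0 otherwise. By (S2), at most $\mathrm{rk}_T(A)$ elements of $B$ lie in this span. Averaging over $B$,
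$$\sum_u\rho_u(T)\big(\mathrm{rk}_T(A)-\mathrm{rk}_{T+u}(A)\big)\le\mathrm{rk}_T(A).$$
Therefore $\frac d{ds}\mathbb E\,\mathrm{rk}_{T_s}(A)\ge-\mathbb E\,\mathrm{rk}_{T_s}(A)$. For $A=O_j$ this yields $\mathbb E\,\mathrm{rk}_{T_s}(O_j)\ge e^{-s}j$.

Set $w_{r+1}=0$. By (S1), and because the weights are nonincreasing and nonnegative,
$$\mathbb E\,w(O^{T_s})=\sum_j(w_j-w_{j+1})\,\mathbb E\,\mathrm{rk}_{T_s}(O_j)\ge e^{-s}\sum_j(w_j-w_{j+1})\,j=e^{-s}w(O).\qquad∎$$

**Proof of Lemma 7.** By submodularity,
$$\frac d{ds}\mathbb Ef(T_s)=\mathbb E\sum_{u\in O^{T_s}}\Delta f(T_s,u)\ge\mathbb Ef(T_s\cup O^{T_s})-\mathbb Ef(T_s).$$
Now add the elements of $O\setminus O^{T_s}$ to $T_s\cup O^{T_s}$ in greedy order. When $o_j$ is added, the current set contains $O_{j-1}$. The gain is therefore at most $w_j$. This includes the case that $o_j$ is already present, since $w_j\ge0$. Hence
$$f(T_s\cup O^{T_s})\ge f(T_s\cup O)-w(O\setminus O^{T_s}).$$
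We have $w(O)=f(O)-f(\emptyset)\le f(O)$. By Lemma 6, $\mathbb E\,w(O\setminus O^{T_s})\le(1-e^{-s})OPT_{ex}$. Substituting and multiplying by $e^s$ proves the claim. ∎

**Proof of Theorem 4.** Lemma 5 and $x\le q$ give the second criterion. For monotone $f$ we have $\mathbb Ef(T_s\cup O)\ge OPT_{ex}$, so the right side in Lemma 7 is at least $OPT_{ex}$. Integrating gives $\mathbb Ef(T_t)\ge te^{-t}OPT_{ex}$. At $t=\ln2$ we have $e^t-1=1$, and Theorem 1 applies. ∎

### A.3 Additional content for Section 2.3

**Proof of Theorem 5.** Inequality (1) and Lemma 5 do not use monotonicity, so only the values need to be bounded.

Each of $R_s$ and $T_s$ contains any given element with probability at most $1-e^{-s}$. For $R_s$ this is immediate. For $T_s$ it holds because an element is added at rate at most 1. Apply Fact 2 to $A\mapsto f(A\cup O)$ for each realization of $O$. This gives
$$\mathbb Ef(R_s\cup O)\ge e^{-s}OPT_{ex},\qquad\mathbb Ef(T_s\cup O)\ge e^{-s}OPT_{ex}.$$

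For (a), Lemma 4 now gives $e^tF(y(t))\ge t\,OPT_{ex}$, and Lemma 3 completes the bound. For (b), Lemma 7 gives
$$e^t\,\mathbb Ef(T_t)\ge OPT_{ex}\int_0^t(2-e^s)\,ds=(2t+1-e^t)\,OPT_{ex}.$$
At $t=1/2$, both $t/(1-t)$ and $e^t-1$ are at most 1, so Theorem 1 applies. ∎

### A.4 Additional content for Section 2.4

**Proof of Theorem 6.** Fix an integer $\ell\ge2$ and a small $\eta>0$. Set $k=\ell^2$ and $p=\eta/(k^2\ell)$, and choose $m$ with $(1-p^k)^m\le\eta$. We call the indices $c\in[m]$ *columns*.

*Part (a).* The matroid has $k$ parts, each of capacity one. Part $j$ consists of an early day $a_j$ and a late day $b_j$. The order is $a_1,\dots,a_k,b_1,\dots,b_k$. There are two disjoint universes, $[k]^m$ and $[\ell]^m$, each with uniform weights summing to 1. The value of a set is the total weight that it covers.

- The early element $(j,c)$ covers $\{\xi\in[k]^m:\xi_c=j\}$. The menu of $a_j$ contains each $(j,c)$ independently with probability $p$.
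- The late element $(j,c,i)$, where $i\in[\ell]$, covers $\{\xi\in[\ell]^m:\xi_c=i\}$. Day $b_j$ is *active* with probability $1/\ell$. An active menu contains each $(j,c,i)$ independently with probability $p$. An inactive menu is empty.

We first bound the prophet. The number $Z$ of active days has mean $\ell$ and variance at most $\ell$. So $Z'=\min\{Z,\ell\}$ satisfies $\mathbb EZ'\ge\ell-\sqrt\ell$. Label the first $Z'$ active days $1,\dots,Z'$. With probability at least $1-2\eta$, both of the following hold:

- some column $c$ has $(j,c)$ on offer for every $j$;
- some column $c'$ has $(j,c',i)$ on offer for every labeled day $b_j$, where $i$ is its label.

The prophet then takes these late elements, and takes $(j,c)$ in every other part. The covered sets are disjoint, so the value is at least $1-1/\ell+Z'/\ell$. Hence
$$OPT\ge2-1/\ell-1/\sqrt\ell-4\eta.$$

Now consider any policy. A *collision* occurs if it accepts two early elements from one column, or two late elements from one column. An accepted element is independent of all later menus. A given later menu of the same kind meets its column with probability at most $\ell p$. There are fewer than $k^2$ relevant pairs of days, so a collision has probability at most $\eta$.

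Let $J$ be the number of early elements accepted. Let $J'$ be the number of active days in the other $k-J$ parts. Distinct columns cover independently. So without a collision, the value is at most
$$2-(1-1/k)^J-(1-1/\ell)^{J'}.$$
Given the early days, $J'$ is binomial with parameters $k-J$ and $1/\ell$. The conditional expectation of $(1-1/\ell)^{J'}$ is therefore $(1-1/k)^{k-J}$. By the AM–GM inequality, the policy earns at most
$$2-\mathbb E\left[(1-1/k)^J+(1-1/k)^{k-J}\right]+2\eta\le2-2(1-1/k)^{k/2}+2\eta.$$
As $\ell\to\infty$ and $\eta\to0$, the ratio of the two bounds tends to $1-e^{-1/2}$.

*Part (b).* Apply Lemma 1 to the instance of part (a). The simulation preserves the order of the days.

*Part (c).* Replace $a_j$ by $m$ consecutive days in part $j$. The $c$-th of them offers $(j,c)$ with probability $p$. Let $b_j$ offer, with probability $1/\ell$, a single element that covers a private item of weight $\omega/\ell$. Every day now offers at most one element.

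The prophet takes all late offers, whose expected value is $\omega$. Independently, with probability at least $1-\eta$, some column is on offer in every part. The prophet uses it in all parts without a late offer. Thus
$$OPT\ge\omega+(1-\eta)(1-1/\ell).$$

For any policy, a collision again has probability at most $\eta$. If the policy accepts $J$ early elements, its conditional expected late value is at most $\omega(1-J/k)$. For $0\le J\le k$ we have $(1-1/k)^J\ge e^{-J/k}-1/k$. So the policy earns at most
$$\max_{0\le\sigma\le1}\left[1-e^{-\sigma}+\omega(1-\sigma)\right]+\frac1k+\eta.$$
The bracket is concave in $\sigma$. Its derivative vanishes at $\sigma=\omega$, where its value is $1-\omega^2$. As $\ell\to\infty$ and $\eta\to0$, the ratio of the two bounds tends to $(1-\omega^2)/(1+\omega)=1-\omega$. ∎
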